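\documentclass[a4paper,10pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\tow}{tow}
\newcommand{\eps}{\varepsilon}

\title{Ramsey numbers and colorings of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\R^d_r(s,n)$ be the Ramsey number for $r$-tuples, restricted to 2-colorings of VC-dimension at most $d$.
For suitable $d$, these include all monotone colorings and all semialgebraic colorings of a given complexity.

For semialgebraic colorings of triples and fixed $s$, the known bounds are $2^{n^{o(1)}}$ from above, by Suk, and $2^{(\log n)^{4/3-o(1)}}$ from below, by Jin and Tomon.
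We show that the growth is quasipolynomial.
In fact, $\R^d_3(s,n)\le 2^{(\log n)^{s-2+o(1)}}$ for every $d$ and $s\ge4$, and no exponent smaller than $s-2$ works for all $d$.

In the diagonal case, Conlon, Fox, Pach, Sudakov, and Suk proved the bound $\tow_{r-1}(n^C)$ for semialgebraic colorings, with $C$ growing with the complexity.
We prove $\R^d_r(n,n)\le \tow_{r-1}(O(n^{2-\beta}))$ for all $r\ge 3$, where $\beta=\beta(d)>0$.
This falls below the Erd\H{o}s--Hajnal--Rado lower bound for unrestricted colorings.
We also show that, in contrast to monotone colorings, the top of the tower is not linear in $n$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{coloring} of the $r$-tuples of a finite vertex set $V$ is a map $c\colon\binom{V}{r}\to\{-,+\}$.
A subset of $V$ is \emph{positive} if all its $r$-tuples have color $+$, \emph{negative} if they all have color $-$, and \emph{monochromatic} in either case.
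The \emph{Ramsey number} $\R_r(s,n)$ is the least $N$ for which every coloring of the $r$-tuples of $N$ vertices has a positive set of size $s$ or a negative set of size $n$.
We put $[m]=\{1,\dots,m\}$, $\tow_1(x)=x$, and $\tow_{h+1}(x)=2^{\tow_h(x)}$.
The symbol $\log$ denotes the binary logarithm.

The classical estimates~\cite{ehr65,er52} for $r\ge3$ are
\begin{equation}\label{eq-classical}
\tow_{r-1}(\Omega(n^2))\le \R_r(n,n)\le\tow_r(O(n)),
\end{equation}
and already $\R_3(4,n)$ is at least $2^{\Omega(n\log n)}$~\cite{cfs10}.
Colorings that come from geometry tend to behave better.
The model result is due to Erd\H{o}s and Szekeres~\cite{es35}: any $\binom{s+n-4}{s-2}+1$ generic points in the plane contain an $s$-cup or an $n$-cap.
This number is polynomial in $n$ for fixed $s$, and it is $2^{\Theta(n)}$ for $s=n$.

Two general frameworks have been used to explain such bounds.
The first is combinatorial.
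A coloring of an ordered set is \emph{monotone} if, inside each $(r+1)$-tuple, the colors of the $r$-tuples switch at most once in the lexicographic order.
Balko~\cite{balko19} proved that the diagonal Ramsey number of monotone colorings is $\tow_{r-1}(\Theta(n))$, matching the upper bounds from~\cite{em13,ms14}.

The second framework is algebraic.
A coloring is \emph{semialgebraic of complexity $t$} if its vertices can be listed as points $p_1,\dots,p_N\in\mathbb{R}^t$ so that the color of each tuple $(p_{i_1},\dots,p_{i_r})$, $i_1<\dots<i_r$, is determined by the signs that $t$ fixed polynomials of degree at most $t$ take on it.
Let $\SR^t_r(s,n)$ be the corresponding Ramsey number.
Conlon, Fox, Pach, Sudakov, and Suk~\cite{cfpss14} proved
\begin{equation}\label{eq-cfpss}
\tow_{r-1}(\Omega(n))\le \SR^t_r(n,n)\le \tow_{r-1}(n^C),
\end{equation}
where $C=C(r,t)$ is large and the lower bound holds once $t$ is large in terms of $r$.
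Lower towers are known under restrictions on the dimension~\cite{bm14} or on the degree~\cite{at26}.
The upper bound in~\eqref{eq-cfpss} exceeds the lower bound in~\eqref{eq-classical}, so these estimates do not show that semialgebraic colorings behave any better than arbitrary ones.

For fixed $s$ the gap is much wider.
It was conjectured in~\cite{cfpss14} that $\SR^t_3(s,n)$ is polynomial in~$n$.
Suk~\cite{suk16} obtained the upper bound $2^{n^{o(1)}}$, and Jin and Tomon~\cite{jt23} refuted the conjecture by proving $\SR^t_3(4,n)\ge 2^{(\log n)^{4/3-o(1)}}$ for some $t$.
We know of no later improvement of either bound.
This leaves the following question.

\begin{problem}\label{prob}
How fast does $\SR^t_3(s,n)$ grow for fixed $s$?
In the diagonal case, can the exponent $C$ in~\eqref{eq-cfpss} be made independent of $t$, or even smaller than $2$?
\end{problem}

We show that the growth for fixed $s$ is quasipolynomial, and that $C$ can be taken smaller than~$2$.
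Both upper bounds hold in a class of colorings that contains the two frameworks above.

\subsection{Colorings of bounded VC-dimension}

The \emph{VC-dimension} of a set family $\mathcal F$ is the largest size of a set $A$ such that every subset of $A$ is a \emph{trace} $F\cap A$ with $F\in\mathcal F$.
For a coloring $c$ and an $(r-1)$-tuple $Y$, let $N_c(Y)$ consist of the vertices $x\notin Y$ with $c(Y\cup\{x\})=+$.
Following Fox, Pach, and Suk~\cite{fps19}, we define the VC-dimension of $c$ as that of the family of all the sets $N_c(Y)$.
A graph is regarded as a coloring of pairs.
We write $\R^d_r(s,n)$ for the Ramsey number restricted to colorings of VC-dimension at most $d$.
The bound $\R^d_r(n,n)\le\tow_{r-1}(n^{O(1)})$, with an exponent depending on $d$, follows from the work of Nguyen, Scott, and Seymour~\cite{nss23}.

Semialgebraic colorings have VC-dimension bounded in terms of $r$ and $t$, by the standard bound on the number of sign patterns~\cite{mat02}.
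Monotone colorings have VC-dimension bounded in terms of $r$, because they are chirotopes of oriented matroids of rank $r$ (see~\cite{ziegler93}), and such a matroid has only $O(a^{r-1})$ covectors on $a$ elements.

We use three facts about a family $\mathcal F$ of VC-dimension at most $d\ge1$ on a finite set.
Throughout, $D=2^{d+1}$.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} $\mathcal F$ has at most $(a+1)^d$ traces on a set of size $a$; see~\cite{mat02}.
\item\label{V2} The dual family has VC-dimension at most $D$; see~\cite{mat02}. Hence the Venn diagram of $a$ members of $\mathcal F$ has at most $(a+1)^D$ nonempty cells.
\item\label{V3} For every probability measure on the ground set and every $\eta\in(0,1]$, we can split $\mathcal F$ into $O_d(\eta^{-d})$ classes so that two sets from the same class have symmetric difference of measure at most $\eta$ (Haussler~\cite{haussler95}).
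\end{enumerate}

\section{Our results}

In asymptotic statements, $n$ tends to infinity and the other parameters are fixed.
We begin with the off-diagonal case.

\begin{theorem}\label{thm-off}
For all $d\ge1$ and $s>r\ge3$,
\[\R^d_r(s,n)\le\tow_{r-1}\big(O((\log n)^{s-r+1}\log\log n)\big).\]
Conversely, for all $s\ge4$ and $\eps>0$ there is a $d$ such that $\R^d_3(s,n)\ge 2^{(\log n)^{s-2-\eps}}$ for large $n$.
\end{theorem}

Thus, for triples, $s-2$ is the optimal exponent valid for all $d$.
The lower bound uses the estimate
\begin{equation}\label{eq-graphs}
\R_2(s-1,k)= k^{s-2-o(1)}\qquad(k\to\infty),
\end{equation}
due to Erd\H{o}s~\cite{erdos} for $s=4$, to Mattheus and Verstraete~\cite{mv24} for $s=5$, and to Brada\v{c}~\cite{bradac26}, in a recent preprint, for all $s$.
Nothing else in the paper depends on~\eqref{eq-graphs}.

Our second result places the diagonal numbers strictly between those of monotone colorings and those of arbitrary colorings.

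\begin{theorem}\label{thm-diag}
For every $d\ge1$ there is a $\beta>0$ such that, for every $r\ge3$,
\[\R^d_r(n,n)\le\tow_{r-1}(O(n^{2-\beta})).\]
If $d$ is large in terms of $r$, then $\R^d_r(n,n)\ge\tow_{r-1}(\Omega(n^{1.01}))$.
\end{theorem}

The upper bound is a theorem of Erd\H{o}s--Hajnal type.
A coloring of the triples of $N$ vertices with bounded VC-dimension has a monochromatic set of size $(\log N)^{1/2+\Omega(1)}$, while in a random coloring the largest one has size $O(\sqrt{\log N})$.
Conlon, Fox, and Sudakov~\cite{cfs12} obtained such a gain for all colorings that avoid a fixed induced pattern, but with complete tripartite hypergraphs in place of cliques.
We have not determined the true exponent in Theorem~\ref{thm-diag}, and we do not know whether it tends to $2$ as $d$ grows.

\subsection{Semialgebraic colorings}

The two upper bounds apply to semialgebraic colorings.
Together with one more construction, they answer Problem~\ref{prob}.

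\begin{theorem}\label{thm-semi}
For all $r\ge3$ and $t$ there is a $\beta>0$ with $\SR^t_r(n,n)\le\tow_{r-1}(O(n^{2-\beta}))$.
For $s\ge4$, $\eps>0$, $t\ge t_0(s,\eps)$, and large $n$,
\[2^{(\log n)^{(s-1)/2-\eps}}\le\SR^t_3(s,n)\le 2^{O((\log n)^{s-2}\log\log n)}.\]
\end{theorem}

Here the exponent of $\log n$ is determined only up to a factor smaller than $2$.
For $s=4$, the lower bound raises the exponent $4/3$ of Jin and Tomon to $3/2-\eps$.

\subsection{Tree-like colorings}

All our upper bounds come from one structure theorem.
By a \emph{tree} we mean a finite rooted tree in which each node is either a \emph{leaf} or a \emph{fork}, the latter having a left and a right child.
We also call the two sides of a fork $0$ and $1$.
A node together with its descendants forms a \emph{branch}.
The lowest common ancestor of $x$ and $y$ is $x\wedge y$.
Each nonempty set $L$ of leaves spans a \emph{subtree}, whose forks are the nodes $x\wedge y$ for distinct $x,y\in L$, with ancestry and sides inherited.
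A tree is \emph{complete of height $m$} if all its leaves have depth $m$.

Any three leaves can be named $x,y,z$ so that $u=x\wedge y$ lies strictly above $v=y\wedge z$.
A coloring $c$ of the triples of leaves is \emph{tree-like} if the color of $\{x,y,z\}$ depends only on $u$ and $v$.
We then denote this color by $c(u,v)$.

\begin{theorem}\label{thm-tree}
For every $d$ there is a $C$ with the following property.
If $m\ge2$ and $c$ is a coloring of the triples of at least $m^{Cm}$ vertices with VC-dimension at most $d$, then some $2^m$ vertices can be identified with the leaves of a complete tree of height $m$ so that $c$ is tree-like on them.
\end{theorem}

\section{Proof of Theorem~\ref{thm-tree}}

We grow a random tree of nested vertex sets.
The set at a node is a random part of a partition of its parent's set, and the partition approximates all the sets $N_c(Y)$.
Since the tree has exponentially many leaves, a union bound would require exponentially accurate partitions, which are too costly to use at every level.
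Instead, we use accuracy exponential in $2^j$ once every $2^j$ levels and apply a chaining argument.

The first lemma is known; see~\cite{bhaskar21,hodges81}.

\begin{lemma}\label{lem-complete}
Let $T$ be a complete tree of height $t$.
\begin{enumerate}[label=(\roman*)]
\item Every set of more than $\sum_{i<j}\binom ti$ leaves contains the leaves of a complete subtree of height $j$.
\item Let the forks be partitioned into $X_1,\dots,X_K$, and let $t_i$ be the largest height of a complete subtree with all forks in $X_i$. Then $t_1+\dots+t_K\ge t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use induction on $t$; the cases $t=0$ and $j=0$ are trivial.
If a set of leaves contains no complete subtree of height $j$, then neither side of the root contains one, and some side contains none of height $j-1$.
Pascal's rule gives~(i).
In~(ii), the vector $(t_1,\dots,t_K)$ dominates the corresponding vectors of both sides.
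If those two differ, it strictly dominates one of them.
If they agree, the class of the root gains one.
\end{proof}

The next lemma is a variant of the regularity lemma for bounded VC-dimension~\cite{fps19}.
A \emph{random part} of a partition is always chosen with probability proportional to its size.

\begin{lemma}\label{lem-partition}
Let $\mathcal F$ have VC-dimension at most $d$ and let $0<\eps\le1/2$.
Every nonempty subset $Q$ of the ground set has a partition into at most $\eps^{-C_0}$ parts, $C_0=C_0(d)$, such that for every $F\in\mathcal F$ the following holds.
If $x,x'$ are independent uniform elements of a random part, then $F$ contains exactly one of them with probability at most $\eps$.
\end{lemma}
\begin{proof}
Apply~\ref{V3} with the uniform measure on $Q$ and $\eta=\eps/2$, choose a representative of each class, and partition $Q$ by the Venn diagram of the representatives.
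The number of parts is bounded by~\ref{V2}.
If $F'$ represents $F$ and $F$ contains exactly one of $x,x'$, then $x$ or $x'$ lies in $F\triangle F'$.
Each of these two points is uniform in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tree}]
Let $N$ be the number of vertices, let $M$ be a power of two with $\max\{8,2m\}\le M\le4m$, and take the complete tree of height $M$.
For $i\in[M]$, put
\[\eps_i=M^{-3}2^{-7\cdot2^j},\quad\text{where $2^j$ is the largest power of two dividing $i$.}\]
Then $\sum_i\log(1/\eps_i)=O(M\log M)$.

Assign the whole vertex set to the root.
If a fork at depth $i-1$ has received a set $Q$, partition $Q$ by Lemma~\ref{lem-partition} for the family $\{N_c(Y)\}$ and $\eps=\eps_i$, and assign to the two children independent random parts.
Let $Q_w$ be the set assigned to a node $w$.
Finally, choose a uniform vertex $x_w\in Q_w$, independently for all nodes.
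The \emph{color} of three nodes is the color of their three vertices; we declare it to be $-$ if these vertices are not distinct.

Let $w_1,w_2,w_3$ be pairwise incomparable nodes, with $w_1$ at depth $i$, and let $w_1'$ be a descendant of $w_1$.
Condition on all choices outside the branch of $w_1$.
This fixes $x_{w_2}$ and $x_{w_3}$, while $x_{w_1}$ and $x_{w'_1}$ are independent uniform elements of the random part $Q_{w_1}$.
Therefore
\begin{equation}\label{eq-replace}
\Pr[\text{replacing $w_1$ by $w_1'$ changes the color of $(w_1,w_2,w_3)$}]\le\eps_i.
\end{equation}

Fix a fork $u$ and a fork $v$ below it.
Let $u_1$ be the child of $u$ whose branch avoids $v$, and let $u_2,u_3$ be the children of $v$.
For $0\le j\le\log M$, a \emph{$j$-triple} consists of one node from the branch of each $u_l$, whose depth is the depth of $u_l$ rounded up to a multiple of $2^j$.
There is a single $0$-triple, there are at most $2^{3\cdot2^j}$ $j$-triples, and the $(\log M)$-triples are exactly the triples of leaves with forks $u$ and $v$.
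Each $(j+1)$-triple descends from a unique $j$-triple.
By three applications of~\eqref{eq-replace}, their colors differ with probability at most $3M^{-3}2^{-7\cdot2^j}$.
Call $(u,v)$ \emph{bad} if its triples of leaves do not all have the same color.
This has probability at most
\[\sum_{j\ge0}2^{6\cdot2^j}\cdot3M^{-3}2^{-7\cdot2^j}\le3M^{-3}.\]

A leaf is \emph{good} if no two of its ancestors form a bad pair.
A given leaf fails to be good with probability at most $3/(2M)$.
By Markov's inequality, at least half of the leaves are good with probability at least $5/8$.

If $Q'$ is a random part of a partition of $Q$ into $K$ parts, then $\mathbb E[1/|Q'|]=K/|Q|$.
Hence distinct leaves $z,z'$ satisfy
\[\Pr[x_z=x_{z'}]\le\mathbb E[1/|Q_z|]\le N^{-1}\prod_i\eps_i^{-C_0}\le4^{-M},\]
provided that $C$ is large.
So all leaves receive distinct vertices with probability at least $1/2$.

Fix an outcome in which both events hold.
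The two forks of a triple are both ancestors of one of its leaves, so $c$ is tree-like on the good leaves.
By Lemma~\ref{lem-complete}(i), these contain a complete subtree of height $M/2\ge m$.
\end{proof}

\paragraph{Comparison with the argument of Erd\H{o}s and Rado}
The proof of~\eqref{eq-cfpss} follows~\cite{er52}.
From $m^{O(m)}$ vertices it extracts a sequence of $m$ vertices in which the color of a triple depends on its first two elements.
This is a tree-like coloring of a tree whose forks lie on a single path.
Theorem~\ref{thm-tree} obtains the whole complete tree at the same cost.

\section{Proof of Theorems~\ref{thm-off} and~\ref{thm-semi}}

The upper bound of Theorem~\ref{thm-off} is proved in Subsection~\ref{sub-offUpper} and its lower bound in Subsection~\ref{sub-offLower}.
Subsection~\ref{sub-semi} gives the lower bound of Theorem~\ref{thm-semi}; the rest of that theorem is a special case of Theorems~\ref{thm-off} and~\ref{thm-diag}.

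\subsection{An upper bound for fixed $s$}\label{sub-offUpper}

The usual reduction~\cite{cfpss14,er52,fps19} lets us concentrate on triples.

\begin{lemma}\label{lem-ER}
For $s,n>r\ge4$ and $M=\R^d_{r-1}(s-1,n-1)$, we have $\R^d_r(s,n)\le M^{O_{d,r}(M)}$.
\end{lemma}
\begin{proof}
Start with all vertices as candidates.
For $i=1,\dots,M$, remove a candidate $v_i$, partition the others by the sets $N_c(Y)$ with $Y\subseteq\{v_1,\dots,v_i\}$, and keep the largest cell.
By~\ref{V2} there are at most $(M^{r-1}+1)^D$ cells, so $M^{O(M)}$ vertices suffice to have a candidate $v_{M+1}$ left.
Color each $(r-1)$-tuple $Y\subseteq\{v_1,\dots,v_M\}$ by $c'(Y)=c(Y\cup\{v_{M+1}\})$.
This coloring has VC-dimension at most $d$.
An $r$-tuple from $v_1,\dots,v_{M+1}$ has the color that $c'$ gives to its first $r-1$ elements.
Thus a monochromatic set of $c'$, together with $v_{M+1}$, is monochromatic of the same color in $c$.
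\end{proof}

A set $W$ of forks that is closed under $\wedge$ is the set of forks of a subtree with $|W|+1$ leaves.
In a tree-like coloring, these leaves form a positive set exactly when $c(u,v)=+$ for all comparable $u,v\in W$.
We then call $W$ and the subtree \emph{positive}, and we define \emph{negative} ones in the same way.

\begin{lemma}\label{lem-chain}
Let $a,j\ge1$ and $g(a,j)=\binom{a+j-2}{a-1}$.
A complete tree of height $g(a,j)$ with a tree-like coloring contains a positive chain of $a$ forks or a negative complete subtree of height $j$.
\end{lemma}
\begin{proof}
This is trivial for $a=1$ or $j=1$, and we use induction on $a+j$.
Let $u$ be the root.
Each side of $u$ has height $g(a-1,j)+g(a,j-1)-1$.
By Lemma~\ref{lem-complete}(ii), it contains a complete subtree of height $g(a-1,j)$ whose forks $v$ satisfy $c(u,v)=+$, or one of height $g(a,j-1)$ whose forks satisfy $c(u,v)=-$.
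If the former occurs on some side, apply induction there and add $u$ to the chain, if a chain is found.
Otherwise apply induction on both sides.
Unless we find a positive chain of $a$ forks, we get two negative complete subtrees of height $j-1$, which we join at $u$.
\end{proof}

Take $m=g(s-1,\lceil\log n\rceil)=O((\log n)^{s-2})$.
Theorem~\ref{thm-tree} and Lemma~\ref{lem-chain} give $\R^d_3(s,n)\le m^{Cm}$.
The upper bound for general $r$ follows by $r-3$ applications of Lemma~\ref{lem-ER}.

\subsection{A lower bound for fixed $s$}\label{sub-offLower}

Our constructions use the stepping-up method of Erd\H{o}s and Hajnal; see~\cite{grs90}.
Order $\{0,1\}^m$ lexicographically and let $\delta(x,y)$ be the first coordinate in which $x$ and $y$ differ.
The \emph{gaps} of $x_0<\dots<x_k$ are the numbers $\delta_i=\delta(x_{i-1},x_i)$.

\begin{lemma}\label{lem-stepVC}
Let $k\ge2$ and let $\chi_1,\chi_2$ be colorings of the $k$-tuples of $[m]$ with VC-dimension at most $d$.
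Suppose that $c$ colors each $(k+1)$-tuple of $\{0,1\}^m$ according to the relative order of its gaps and, if these are distinct, the colors of $\{\delta_1,\dots,\delta_k\}$ in $\chi_1$ and $\chi_2$.
Then the VC-dimension of $c$ is bounded in terms of $k$ and $d$.
\end{lemma}
\begin{proof}
It suffices to show that the sets $N_c(Y)$ have $a^{O_{k,d}(1)}$ traces on any set $A$ of size $a\ge2$.
For $x<y<z$ we have $\delta(x,z)=\min\{\delta(x,y),\delta(y,z)\}$.
Hence inserting a point into a nonempty set adds exactly one element to its multiset of gaps.

Insert the $k$ points of $Y$ into $A$ one by one.
For each, record its position and how the gaps next to it compare with each other and with the earlier gaps.
There are $a^{O(k)}$ possible records.
For each $x\in A\setminus Y$, the record determines the relative order of the gaps of $Y\cup\{x\}$, and also which gap of $A\cup Y$ is added to the multiset $E$ of gaps of $Y$.
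If $E$ has repetitions, this determines $N_c(Y)\cap A$.
Otherwise we also need the traces of $N_{\chi_1}(E)$ and $N_{\chi_2}(E)$ on the gaps of $A$ and on the at most $k$ new gaps.
By~\ref{V1}, there are at most $(2^ka^d)^2$ choices for these.
\end{proof}

Given graphs $G^+$ and $G^-$ on $[m]$, define a coloring $c[G^+,G^-]$ of the triples of $\{0,1\}^m$ as follows.
If $\delta_1<\delta_2$, the color is $+$ exactly when $\delta_1\delta_2$ is an edge of $G^+$.
If $\delta_1>\delta_2$, it is $-$ exactly when $\delta_1\delta_2$ is an edge of $G^-$.
This coloring is tree-like on the complete tree with leaves $\{0,1\}^m$, in which $x\wedge y$ has \emph{level} $\delta(x,y)$.
The graph $G^+$ decides $c(u,v)$ when $v$ is on the right side of $u$, and $G^-$ decides it when $v$ is on the left side.

The idea of the next lemma comes from~\cite{cfs10,jt23}.

\begin{lemma}\label{lem-stepOff}
Let $G$ be a $K_{s-1}$-free graph on $[m]$ with no independent set of size $\alpha$.
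In $c[G,K_m]$, positive sets have fewer than $s$ elements and negative sets have at most $(m+1)^\alpha$ elements.
\end{lemma}
\begin{proof}
In a positive subtree no fork is on the left side of another.
So the forks form a chain, and their levels form a clique of $G$.
In a negative subtree, assign to each leaf the levels of the forks at which the path to it turns right.
This is an independent set of $G$, and distinct leaves get distinct sets.
\end{proof}

Fix a small $\eta>0$ and put $k=\lfloor(\log n)^{1/(1+2\eta)}\rfloor$.
By~\eqref{eq-graphs}, there is a $K_{s-1}$-free graph on $m=k^{s-2-o(1)}$ vertices with no independent set of size $k$.
By Tur\'an's theorem, any $\alpha=\lceil8k^{1+\eta}\ln m\rceil$ of its vertices span at least $\alpha^2/(4k)$ edges.
Form $G$ by keeping each edge independently with probability $k^{-\eta}$.
The expected number of independent sets of size $\alpha$ is at most $m^\alpha\exp(-\alpha^2/(4k^{1+\eta}))=o(1)$.
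For $b=\lceil2s/\eta\rceil$, the expected number of copies of $K_{b,b}$ is at most $m^{2b}k^{-\eta b^2}=o(1)$.

Fix a graph $G$ with neither of these.
Being $K_{b,b}$-free, it has VC-dimension less than $2b$.
By Lemma~\ref{lem-stepVC}, the VC-dimension of $c[G,K_m]$ is at most some $d=d(s,\eta)$.
As $(m+1)^\alpha<n$, Lemma~\ref{lem-stepOff} gives $\R^d_3(s,n)>2^m$.
Taking $\eta$ small completes the proof of Theorem~\ref{thm-off}.

\subsection{A semialgebraic lower bound}\label{sub-semi}

We imitate a random graph by a semialgebraic one.
Fix a small $\eta>0$ and put
\[q=\lfloor(\log n)^{1/(1+3\eta)}\rfloor,\qquad Q=\lceil q^\eta\rceil,\qquad m=\lfloor q^{(s-1)/2}/\log q\rfloor.\]
Let $e$ and $h$ be constants, large in terms of $s$ and $\eta$.
An affine subspace of codimension $j$ contains at most a $Q^{-j}$ fraction of $[Q]^e$.
Since $m^sQ^{s-e}<1$, a random choice gives points $b_1,\dots,b_m\in[Q]^e$ of which any $s-1$ are affinely independent.
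Now choose independent uniform vectors $a_{i,l}\in[q]^e$ for $i\in[m]$ and $l\in[h]$.
Join $i<j$ by an edge if $\langle a_{i,l},b_j-b_i\rangle=0$ for some $l$.

By affine independence, a vertex is adjacent to $j\le s-2$ given later vertices with probability at most $(h/q)^j$.
So the expected number of copies of $K_{s-1}$ is at most $m^{s-1}(h/q)^{\binom{s-1}2}=o(m)$.

Let $S$ be a set of $\alpha=eqQ^2$ vertices.
For $i\in S$ and uniform $a\in[q]^e$, let $\pi_i$ be the probability that no later $j\in S$ has $\langle a,b_j\rangle=\langle a,b_i\rangle$.
For each $a$, these inner products take at most $eqQ$ values, so $\sum_{i\in S}\pi_i\le eqQ$.
By the inequality of arithmetic and geometric means, $S$ is independent with probability $\prod_{i\in S}\pi_i^h\le Q^{-h\alpha}=o(m^{-\alpha})$.
Thus, after deleting a vertex from each $K_{s-1}$ and renumbering, we obtain a $K_{s-1}$-free graph $G$ on $m'\ge m/2$ vertices with no independent set of size $\alpha$.
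Again $(m'+1)^\alpha<n$.

To realize $c[G,K_{m'}]$, we use the embedding from~\cite{emrs14}.
Let $p_i=(1,i,b_i,a_{i,1},\dots,a_{i,h})$ and represent $x\in\{0,1\}^{m'}$ by $\sum_ix_i\xi^ip_i$, where $\xi>0$.
The difference of the points representing $x$ and $y$, divided by its first coordinate, tends to $p_{\delta(x,y)}$ as $\xi\to0$.
A triple with gaps $(i,j)$ has color $+$ exactly when $j-i>1/2$ and $|\langle a_{i,l},b_j-b_i\rangle|<1/2$ for some $l$.
The quantities involved are integers, so for small $\xi$ we may evaluate these conditions on the normalized differences instead.
After clearing denominators, the complexity depends only on $e$ and $h$.
Lemma~\ref{lem-stepOff} now gives $\SR^t_3(s,n)>2^{m/2}$, which is the desired bound when $\eta$ is small.

\section{Proof of Theorem~\ref{thm-diag}}

\subsection{An upper bound for $s=n$}

By Lemma~\ref{lem-ER} and Theorem~\ref{thm-tree}, it is enough to bound the height of a complete tree with a tree-like coloring and no monochromatic set of size $n$.
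We first prove an inequality that gives the bound $2n^2$, and then use the VC-dimension once more to lower the exponent.

The \emph{weight} of a set $X$ of forks of a tree $T$ is $\mu_T(X)=\sum_{u\in X}2^{-\operatorname{depth}(u)}$, with depths measured in $T$.
We write $\mu(T)$ for the weight of all forks; a complete tree of height $m$ has weight $m$.
A tree is \emph{balanced} if the weight of the branch at each non-root node lies in $[w-2,w]$, where $w$ is the weight of the branch at its parent.
Similar notions appear in online learning~\cite{fhmm23}.

\begin{lemma}\label{lem-balanced}
For every set $X$ of forks of $T$, there is a balanced subtree $S$ with all forks in $X$ and with $\mu(S)\ge\mu_T(X)$.
\end{lemma}
\begin{proof}
This is trivial for a single leaf.
Otherwise take such subtrees $S_0,S_1$ on the two sides of the root, by induction.
If the root is in $X$ and $|\mu(S_0)-\mu(S_1)|\le2$, join them; the result has weight $1+(\mu(S_0)+\mu(S_1))/2$.
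In all other cases, take the heavier of the two.
\end{proof}

Fix a tree-like coloring.
For a set $X$ of forks, let $\omega^+(X)$ be one plus the largest size of a positive $\wedge$-closed subset of $X$.
Equivalently, it is the largest number of leaves of a positive subtree with all forks in $X$.
Define $\omega^-(X)$ similarly.
When $X$ consists of all forks of $T$, we write $\omega^\pm(T)$.
If $u\in X$, the sets $X_0,X_1\subseteq X$ lie on different sides of $u$, and $c(u,v)=\sigma$ for all $v\in X_0\cup X_1$, then
\begin{equation}\label{eq-glue}
\omega^\sigma(X)\ge\omega^\sigma(X_0)+\omega^\sigma(X_1).
\end{equation}

\begin{lemma}\label{lem-product}
For every real $q\ge1$ and every set $X$ of forks of a tree $T$ with a tree-like coloring,
\[\mu_T(X)+2\le2\,\omega^+(X)^q\,\omega^-(X)^{1/q}.\]
The same holds with the colors exchanged.
\end{lemma}
\begin{proof}
We use the classical inequality
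\begin{equation}\label{eq-twoPoint}
(1-x^q)^q+(1-y^q)^q\ge1\qquad\text{for }x,y\ge0,\ x+y\le1.
\end{equation}
To check it, assume $y=1-x\ge x$.
Equality holds at $x=0$, and the derivative in $x$ is $q^2\big((y(1-y^q))^{q-1}-(x(1-x^q))^{q-1}\big)$.
This is nonnegative, since convexity gives $\frac{1-y^q}{1-y}\ge\frac{1-x^q}{1-x}$.

We now use induction on the number of leaves, the case of one leaf being trivial.
By Lemma~\ref{lem-balanced}, we may assume that $T$ is balanced and that $X$ contains all its forks.
Let $u$ be the root, let $T_0,T_1$ be the branches at its children, and let $X_i^\sigma$ consist of the forks $v$ of $T_i$ with $c(u,v)=\sigma$.
Put $a_i=\omega^+(X_i^+)/\omega^+(T)$ and $b_i=\omega^-(X_i^-)/\omega^-(T)$.
For both values of $i$, balance and the induction hypothesis give
\[\mu(T)+2\le(\mu_{T_i}(X_i^+)+2)+(\mu_{T_i}(X_i^-)+2)\le2\,\omega^+(T)^q\omega^-(T)^{1/q}\big(a_i^q+b_i^{1/q}\big).\]
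By~\eqref{eq-glue}, $a_0+a_1\le1$ and $b_0+b_1\le1$.
So~\eqref{eq-twoPoint} implies $b_i\le(1-a_i^q)^q$ for some $i$, and for this $i$ the last factor is at most $1$.
\end{proof}

\begin{lemma}\label{lem-labels}
In a complete tree of height $t\ge1$, give one of $K$ labels to each pair $(u,z)$, where $z$ is a leaf below the fork $u$.
Then there is a complete subtree of height at least $\lfloor t/\log(2tK)\rfloor/K^2$ in which the label of $(u,z)$ depends only on whether $z$ is on the left or on the right side of $u$.
\end{lemma}
\begin{proof}
We claim that any set $L$ of at least $(2tK)^j$ leaves contains a complete subtree of height $j$ in which the label depends only on $u$ and the side.
For $j\ge1$, walk down from the root, always into the side with more leaves of $L$.
The $t$ abandoned branches contain $|L|-1\ge|L|/2$ of these leaves.
Hence some fork $u$ has at least $|L|/(2t)$ of them on each side.
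On each side keep the leaves $z$ with the most frequent label of $(u,z)$, and use induction on $j$.
This proves the claim.
Now classify the forks by their two labels and apply Lemma~\ref{lem-complete}(ii).
\end{proof}

\begin{lemma}\label{lem-main}
Let $\theta=1/(20D)$.
If a tree $T^*$ has a tree-like coloring of VC-dimension at most $d$ with no monochromatic set of $n$ leaves, then $\mu(T^*)=O(n^{2-\theta^2/2})$.
\end{lemma}
\begin{proof}
Let $n$ be large, write $\phi=\omega^++\omega^-$, and put
\[\gamma=\theta^2/4,\qquad Z=n^{2-2\theta},\qquad\Lambda=n^{\theta^2-1}/4.\]
Let $X$ be a set of forks of a subtree $S$, and let $x=\mu_S(X)$.
Lemma~\ref{lem-product} with $q=1$ gives
\begin{equation}\label{eq-crude}
\omega^\pm(X)\ge x/(2n)\qquad\text{and}\qquad x\le2n^2.
\end{equation}
With $q=1/(1-\theta)$, it gives a better rate for light sets:
\begin{equation}\label{eq-light}
\omega^\pm(X)\ge\Big(\frac{x+2}2\Big)^{1-\theta}n^{-(1-\theta)^2}\ge\Lambda(x+2)\qquad\text{if }x\le3Z.
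\end{equation}

We claim that $\phi(T)\ge\Lambda\mu(T)^{1-\gamma}$ for every subtree $T$.
This yields $\mu(T^*)^{1-\gamma}\le8n^{2-\theta^2}$, which implies the lemma.

Suppose that $T$ is a counterexample with the fewest leaves.
Put $h=\mu(T)$ and $\lambda=\Lambda h^{-\gamma}$, so that $\phi(T)<\lambda h$.
By Lemma~\ref{lem-balanced}, $T$ is balanced, and by~\eqref{eq-light}, $h>3Z$.
Let $t=\lfloor\gamma Z/20\rfloor$.
By balance, the nodes of depth at most $t$ form a complete tree $U$ of height $t$.
Each leaf $z$ of $U$ is the root of a branch $B_z$ of $T$ with
\[2Z<h-2t\le\mu(B_z)\le h.\]
We identify $B_z$ with its set of forks and abbreviate $\mu_{B_z}$ to $\mu_z$.
By minimality and Lemma~\ref{lem-balanced}, every $X\subseteq B_z$ has $\phi(X)\ge\Lambda\mu_z(X)^{1-\gamma}$.
In particular,
\begin{equation}\label{eq-minimal}
\phi(X)\ge\lambda\mu_z(X),\qquad\text{and}\qquad\phi(X)\ge2^\gamma\lambda\mu_z(X)\ \text{ if }\mu_z(X)\le h/2.
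\end{equation}

For a fork $u$ of $U$ above $z$, let $P(u,z)=\{v\in B_z: c(u,v)=+\}$.
Label $(u,z)$ by $-$ if $\mu_z(P(u,z))\le Z$, by $+$ if $\mu_z(B_z\setminus P(u,z))\le Z$, and by $0$ otherwise.
Lemma~\ref{lem-labels} gives a complete subtree $U_1$ of $U$, of height $t_1=\Omega(t/\log n)$, with one label for all left sides and one for all right sides.

\medskip\noindent\emph{Case 1: the two labels are $+$ and $-$.}
Here every fork of $U_1$ cuts off a light set, and we profit from~\eqref{eq-light}.
By symmetry, let $+$ be the left label.
Let $T_1$ consist of $U_1$ and the branches $B_z$ at its leaves.
Give price $p(v)=\Lambda$ to the forks $v$ of $U_1$, and price $p(v)=\lambda$ to the other forks of $T_1$.
For a node $u$ of $U_1$ and a set $X$ of forks in the branch of $T_1$ at $u$, put
\[\nu_u(X)=\sum_{v\in X}p(v)2^{-\operatorname{dist}(u,v)},\]
with distances measured in $T_1$.
We prove $\phi(X)\ge\nu_u(X)$ by induction from the leaves of $U_1$, where it holds by~\eqref{eq-minimal}.

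Let $u$ have children $u_0,u_1$, and let $X_0,X_1$ be the parts of $X$ on its two sides.
We are done if $\nu_{u_i}(X_i)\ge\nu_u(X)$ for some $i$.
Otherwise $u\in X$, and $\nu_{u_i}(X_i)\ge\nu_u(X)-2\Lambda$ for both $i$.
Let
\[E_0=\{v\in X_0:c(u,v)=-\},\qquad E_1=\{v\in X_1:c(u,v)=+\},\]
and let $e_i$ be the weight of $E_i$ in the branch of $T_1$ at $u_i$.
The labels give $e_i\le t+Z\le3Z$.
If $e_0\le e_1$, then~\eqref{eq-glue} for the color $+$, the induction hypothesis, and~\eqref{eq-light} give
\[\phi(X)\ge\phi(X_0\setminus E_0)+\omega^+(E_1)\ge\nu_{u_0}(X_0)-\Lambda e_0+\Lambda(e_1+2)\ge\nu_u(X).\]
If $e_1<e_0$, we use $\phi(X)\ge\phi(X_1\setminus E_1)+\omega^-(E_0)$ in the same way.

At the root we obtain $\phi(T)\ge\Lambda t_1+\lambda(h-2t)$.
Since $\Lambda/\lambda=h^\gamma$ is much larger than $\log n$, this is at least $\lambda h$, a contradiction.

\medskip\noindent\emph{Case 2: both labels lie in $\{+,0\}$, or both lie in $\{-,0\}$.}
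Then, within $U_1$, either all the sets $P(u,z)$ have weight more than $Z$, or all their complements do.
Put $k=\lceil4n^2/t\rceil=\Theta(n^{2\theta})$.

Fix $z$.
For each ancestor $u$ choose a leaf $x_u$ of $T$ on the side of $u$ that avoids $z$, and for each $v\in B_z$ choose a pair $Y_v$ of leaves with lowest common ancestor $v$.
Then $v\in P(u,z)$ exactly when $x_u\in N_c(Y_v)$.
By~\ref{V2}, the sets $P(u,z)$ form a family of VC-dimension at most $D$.
By~\ref{V3}, they split into
\[K=O((hk/t)^D)=O(n^{4\theta D})=O(n^{1/5})\]
classes, such that two sets in a class differ on a set of weight at most $t/(2k)$.

Number the classes for each $z$, and apply Lemma~\ref{lem-labels} to $U_1$ with these numbers as labels.
The resulting tree has height $\Omega(n^{8/5-2\theta}/\log^2n)$.
Let $U_2$ be its branch reached by going left at the root $w_0$ and then right at the next fork $w_1$.
It is complete of height at least $n^{3/2}$.
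For its leaves $z$, put $P_i(z)=P(w_i,z)$.
Then
\begin{equation}\label{eq-close}
\mu_z\big(P(u,z)\triangle P_i(z)\big)\le t/(2k)\quad\text{whenever $z$ is on side $i$ of a fork $u$ of $U_2$.}
\end{equation}

Suppose that $\mu_z(P_0(z)\cap P_1(z))\ge t$ for at least a third of the leaves of $U_2$.
By Lemma~\ref{lem-complete}(i), these leaves contain a complete subtree of height at least $n^{3/2}/3\ge2kn$.
By~\eqref{eq-crude}, it has a positive subtree $S$ with exactly $k$ leaves.
For each leaf $z$ of $S$, let $X_z$ be the intersection of the sets $P(u,z)$ over the fewer than $k$ forks $u$ of $S$ above $z$.
By~\eqref{eq-close}, $\mu_z(X_z)\ge t/2$.
Attaching to $S$ a largest positive subtree from each $X_z$, we get $\omega^+(T)\ge kt/(4n)\ge n$ by~\eqref{eq-crude}, which is impossible.
The same argument applies to the color $-$ and the complements of $P_0(z)$ and $P_1(z)$.

Hence at least a third of the leaves $z$ of $U_2$ are \emph{neutral}, meaning that both $P_0(z)\cap P_1(z)$ and $B_z\setminus(P_0(z)\cup P_1(z))$ have weight less than $t$.
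For a neutral leaf, put $A_i(z)=P_i(z)\setminus P_{1-i}(z)$.
The assumption of Case~2 gives
\[\mu_z(A_i(z))\ge Z-t,\qquad\text{and we have}\qquad\mu_z(A_0(z))+\mu_z(A_1(z))\ge h-4t.\]
Let $a_i^\sigma(z)$ be the minimum of $\omega^\sigma(A_i(z)\setminus E)$ over all sets $E\subseteq B_z$ with $\mu_z(E)\le t$.
There are more than $n^4$ neutral leaves, so two of them, $z$ and $z'$, have the same four numbers $a_i^\sigma$.
Let $z$ be on the left side of $u=z\wedge z'$.
By~\eqref{eq-close}, apart from exceptions of weight at most $t$, we have $c(u,v)=+$ on $A_0(z)$ and $A_1(z')$, and $c(u,v)=-$ on $A_1(z)$ and $A_0(z')$.
Using~\eqref{eq-glue} for both colors,
\[\phi(T)\ge a_0^++a_1^++a_1^-+a_0^-.\]

Let $A_i'$ be obtained from $A_i(z)$ by deleting two sets $E$ that attain $a_i^+$ and $a_i^-$.
Then $\phi(A_i')\le a_i^++a_i^-$.
The disjoint sets $A_0',A_1'$ have total weight at least $h-8t$, and the lighter one has weight between $Z-3t$ and $h/2$.
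By~\eqref{eq-minimal} and the choice of $t$,
\[\phi(T)\ge\phi(A_0')+\phi(A_1')\ge\lambda(h-8t)+(2^\gamma-1)\lambda(Z-3t)\ge\lambda h.\]
This contradiction proves the claim.
\end{proof}

Theorem~\ref{thm-tree} and Lemma~\ref{lem-main} give $\log\R^d_3(n,n)=O(n^{2-\theta^2/2}\log n)$.
With Lemma~\ref{lem-ER}, we obtain the upper bound of Theorem~\ref{thm-diag} for $\beta=\theta^2/3$.

\subsection{A lower bound for $s=n$}

We use $c[G^+,G^-]$ for two triangle-free graphs, each of which has unusually small independent sets inside the neighborhoods of the other.

Let $\ell$ be large and $M=\ell^{17}$.
The deletion argument of Erd\H{o}s~\cite{erdos} gives a graph $\Gamma$ on $\ell$ vertices with no cycle of length $3$ or $4$ and with independence number at most $\ell^{4/5}$.
A \emph{gadget} consists of a copy of $\Gamma$, called its \emph{base}, and $\ell^2$ further vertices, called \emph{apexes}.
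Place $M$ gadgets of sign $+$ and $M$ gadgets of sign $-$ in $[M]$ by independent uniform injections.
A gadget of sign $\sigma$ contributes the edges of its base to $G^{-\sigma}$.
It contributes to $G^\sigma$ all pairs $i<j$ such that $i$ is one of its apexes and $j$ is in its base.

The following three statements hold with probability $1-o(1)$.
\begin{enumerate}[label=(\alph*)]
\item Each vertex is an apex of at most $4\ell^2$ gadgets and lies in at most $4\ell$ bases.
This follows from Chernoff's bound.
\item Neither graph has an independent set of size $\alpha=\lceil4M\ell^{-3}\ln M\rceil$.
Indeed, let $|S|=\alpha$ and $\rho=\alpha/M$.
Since $\rho\ell^2=o(1)$, a gadget has both an apex and a base vertex in $S$ with probability $(1-o(1))\ell^3\rho^2$.
Given this, some such pair is in the right order with probability at least $1/2$.
Finally, $M^\alpha\exp(-M\ell^3\rho^2/3)=o(1)$.
\item The vertex sets of the gadgets form at most $M/2$ Berge cycles of lengths $2$, $3$, and $4$.
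Indeed, the expected number of cycles of length $j\le4$ is at most $M^j(2M)^j(2\ell^2/M)^{2j}=O(\ell^{16})$.
\end{enumerate}

Fix such an outcome, delete one of the $j$ connecting vertices of each such cycle, and restrict both graphs to the remaining $m\ge M/2$ vertices.
Two gadgets now share at most one vertex, and every cycle of length $3$ or $4$ in $G^\sigma$ lies in a single gadget.
Inside a gadget, $G^\sigma$ is either a subgraph of $\Gamma$ or a bipartite graph in which the neighborhoods of vertices from the same class are nested.
In particular, $G^\sigma$ is triangle-free.

The VC-dimension of $G^\sigma$ is at most $2$.
Otherwise some vertices $w,w_1,w_2$ would have neighborhoods with traces $\{x,y,z\}$, $\{x,y\}$, and $\{x,z\}$ on a triple $\{x,y,z\}$.
The cycles $xwyw_1$ and $xwzw_2$ share an edge, so they would lie in the same gadget, where the neighborhoods of $w_1$ and $w_2$ would not be nested.
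By Lemma~\ref{lem-stepVC}, the VC-dimension of $c[G^+,G^-]$ is bounded by an absolute constant.

Consider a positive subtree.
The levels of the forks on its leftmost path are independent in $G^-$, so there are fewer than $\alpha$ such forks.
Let $u$ be one of them, at level $i$.
All forks on the right side of $u$ have levels in the set $N_i$ of later neighbors of $i$ in $G^+$.
As $G^+$ is triangle-free, none of these forks is on the right side of another.
They therefore form a path going left, and their levels are independent in $G^-$.

By~(a), the set $N_i$ is covered by at most $4\ell^2$ bases of gadgets of sign $+$ and at most $4\ell^2$ further vertices.
Thus a subset of $N_i$ that is independent in $G^-$ has at most $8\ell^{14/5}$ elements.
Altogether, the subtree has at most
\[\alpha(1+8\ell^{14/5})=O(\ell^{84/5}\log\ell)\]
forks.
The same bound holds for negative subtrees, with left and right exchanged.
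Since $17/(84/5)>1.01$, we get $\R^d_3(n,n)\ge2^{\Omega(n^{1.01})}$ for an absolute constant $d$.

Finally, let $\chi$ be a coloring of the $k$-tuples of $[m]$, $k\ge3$, with no monochromatic set of size $n$.
The stepping-up lemma~\cite[Section~4.7]{grs90} gives a coloring of the $(k+1)$-tuples of $\{0,1\}^m$ with no monochromatic set of size $2n+k-4$.
In it, the color of a tuple depends only on the relative order of its gaps and on their color in $\chi$.
By Lemma~\ref{lem-stepVC}, the VC-dimension stays bounded.
Applying this step $r-3$ times completes the proof of Theorem~\ref{thm-diag}.

\end{document}
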